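\documentclass[12pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{example}[equation]{Example}
\newcommand{\PP}{\mathbb P}
\newcommand{\CC}{\mathbb C}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\kbar}{\overline k}
\newcommand{\hhat}{\hat h}
\newcommand{\cE}{\mathcal E}
\newcommand{\cB}{\mathcal B}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\Lb}{\overline L}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Equidistribution of small hypersurfaces]
{Equidistribution of Small Hypersurfaces, Green Currents, and the Exceptional Set}
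\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\varphi$ be an endomorphism of $\PP^r$ of degree at least $2$ over a number field, and let $Y_n$ be distinct irreducible hypersurfaces whose canonical heights tend to zero. We show that the Galois orbits of the $Y_n$ are equidistributed, as currents and at every place, with respect to the Green current of $\varphi$ if and only if their multiplicity at each point of the exceptional set of $\varphi$ is negligible compared with their degree. This condition is empty for a generic $\varphi$. It is automatic for $r=1$, where the statement is the equidistribution theorem of Baker and Rumely.

The main ingredient is a multiplicity estimate: a form whose canonical sup norms are small cannot vanish to an order comparable with its degree at a point outside the exceptional set. We prove it by potential theory on auxiliary curves of small height.
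\end{abstract}

\maketitle

Let $k$ be a number field, and let $\varphi:\PP^r\to\PP^r$ be a morphism of degree $d\ge2$ over $k$. For $r=1$, Baker and Rumely \cite{BR} proved that the Galois orbits of distinct points of canonical height tending to zero are equidistributed at every place. The same result was found by Chambert-Loir \cite{CL} and, with a rate, by Favre and Rivera-Letelier \cite{FRL}.

A Galois orbit in $\PP^1$ is both a zero-cycle and a divisor, so there are two ways to extend this theorem to $\PP^r$. For zero-cycles the extension is Yuan's theorem \cite{Yu}. It has since been made quantitative \cite{Yap} and extended to other heights \cite{YZ,BS}. In this paper we prove the extension to divisors. The limit is then the Green current $T_v$, and we give a necessary and sufficient condition for convergence.

Small subvarieties were studied by Baker and Ih \cite{BI}, Autissier \cite{Au} and Yuan \cite{Yu}, whose results concern measures. For a generic sequence of small hypersurfaces, Yuan's theorem determines the limit of $[D_n]\wedge T_v^{r-1}/\deg D_n$, where $D_n$ is the Galois orbit. It does not determine the limit of $[D_n]/\deg D_n$, which can differ from $T_v$ (Example~\ref{Ex}). Convergence of the currents is known for the full preimages of a fixed hypersurface \cite{FS,FJ,DS1} and for almost all small sections of an arithmetically ample bundle \cite{Wi}. To our knowledge it has not been deduced, for a general $\varphi$, from smallness of the height.

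The proof has three steps. First, Siegel's lemma shows that an equation of $D_n$, multiplied by a form of negligible degree, has small sup norm at every place. Second, such forms have negligible multiplicity at every point outside the exceptional set. Third, if their multiplicities are negligible everywhere, then Siegel's lemma shows that they cannot be exponentially small on any ball. The second step is the main one. It plays the product formula on an auxiliary curve against an estimate for plurisubharmonic functions along inverse branches of $\varphi$.

\section{Notation}

\begin{itemize}
\item[$|\cdot|_v$] the absolute value on $\CC_v$ extending the standard one on $\QQ_v$, for a place $v$ of $k$. We fix embeddings $\kbar\subset\CC_v$, and give $\CC_v^{r+1}$ the max norm $\|\cdot\|_v$.
\item[$\kappa_v$] the weight $[k_v:\QQ_v]/[k:\QQ]$.
\item[$F$] a lift $(F_0,\dots,F_r)$ of $\varphi$ by forms of degree $d$ over $k$. Iterates are written $\varphi^{(m)}$ and $F^{(m)}$.
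\item[$V_N$] the space of forms of degree $N$ in $k[X_0,\dots,X_r]$.
\item[$B(x,\rho)$] for $0<\rho<1/2$, the image in $\PP^r(\CC_v)$ of the closed polydisc of radius $\rho$ about a lift of $x$ of norm $1$. We call it a ball.
\item[$\mult_W$] the multiplicity at the generic point of a subvariety $W$. Subvarieties are closed and irreducible over $\kbar$.
\item[$dd^c$] normalized so that $dd^c\log|z|=\delta_0$.
\end{itemize}

\section{Overview}

\subsection{An equidistribution result for hypersurfaces in $\PP^r$.}

The homogeneous local heights
\[
G_v(x)=\lim_{m\to\infty}d^{-m}\log\|F^{(m)}(x)\|_v
\]
satisfy $G_v\circ F=dG_v$ and $\bigl|G_v-\log\|\cdot\|_v\bigr|\le\gamma_v$, with constants $\gamma_v$ that vanish for almost all $v$. Put $\gamma=\sum\kappa_v\gamma_v$. The limit is uniform, so $G_v$ is uniformly continuous on $\{1/2\le\|x\|_v\le2\}$. For a nonzero form $P$ of degree $N$, put
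\[
u_{P,v}=\frac1N\log|P|_v-G_v,\qquad
\|P\|_v=\sup_{x\ne0}|P(x)|_v\,e^{-NG_v(x)} .
\]
The function $u_{P,v}$ is defined on $\PP^r(\CC_v)$ and extends to the Berkovich space.

The $G_v$ define the canonical adelic metric on $\cO(1)$, and we write $\Lb$ for the metrized bundle \cite{Zh}. The \emph{Green current} is $T_v=c_1(\Lb)_v$, and the canonical measure is $\mu_v=T_v^r$. If $v$ is archimedean, then $G_v$ is plurisubharmonic and H\"older continuous, and $T_v=dd^cG_v$. In that case $\mu_v$ gives no mass to proper analytic sets, and $\varphi^*\mu_v=d^r\mu_v$; see \cite{DS2}. We normalize the canonical height of an effective cycle $W$ of dimension $e$ by
\[
\hhat(W)=\Lb^{e+1}\cdot W/\deg W .
\]
For a point this is the Call--Silverman height.

Let $D_n$ be effective divisors. If $v$ is archimedean, we write $[D_n]/\deg D_n\to T_v$ for weak convergence of currents. If $v$ is nonarchimedean, the same notation means that
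\[
\frac{1}{\deg D_n}\,c_1(\overline M_1)\cdots c_1(\overline M_{r-1})\,\delta_{D_n}
\ \longrightarrow\ c_1(\overline M_1)\cdots c_1(\overline M_{r-1})\,c_1(\Lb)_v
\]
weakly on the Berkovich space, for all line bundles $\overline M_i$ on $\PP^r_{\CC_v}$ with semipositive model metrics. These are the measures of \cite{CL}. For $r=1$, both definitions give weak convergence of measures.

Only finitely many proper closed subsets $E\subset\PP^r_{\kbar}$ are \emph{totally invariant}, in the sense that $\varphi^{-1}(E)=E$. Their union $\cE$ is the \emph{exceptional set}. It is empty for all $\varphi$ in a dense Zariski open set of maps \cite{DS1,DS2}.

\begin{theorem}[Main Theorem]\label{Main}
Let $Y_n$ be distinct irreducible hypersurfaces in $\PP^r_{\kbar}$ with $\hhat(Y_n)\to0$, and let $D_n$ be the sum of the Galois conjugates of $Y_n$ over $k$. The following are equivalent.

$A)$ $\mult_xD_n=o(\deg D_n)$ for each $x\in\cE(\kbar)$.

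$B)$ $[D_n]/\deg D_n\to T_v$ for every place $v$ of $k$.

$C)$ $[D_n]/\deg D_n\to T_v$ for one archimedean place $v$.

\noindent In particular, if $\cE=\varnothing$, then $B)$ holds for every such sequence.
\end{theorem}

Northcott's theorem gives $\deg D_n\to\infty$. For $r=1$ all multiplicities are at most $1$, so A) holds and we recover the main theorem of \cite{BR}. For $r\ge2$ condition A) can fail.

\begin{example}\label{Ex}
Let $\varphi=[X_0^d:X_1^d:X_2^d]$, and let $Y_n$ be the curve $X_0^n=X_1^{n-1}X_2$. It is the closure of a subtorus, so it has height zero. Its multiplicity at the exceptional point $[0:0:1]$ is $n-1$.
\end{example}

If $H$ is an irreducible hypersurface, then each component of $(\varphi^{(n)})^{-1}(H)$ has height $d^{-n}\hhat(H)$. Thus Theorem~\ref{Main} applies to single Galois orbits of components, however small a part of the full preimage they form.

Call a subvariety \emph{special} if it is totally invariant under some iterate of $\varphi$. Special subvarieties are known to be linear for $r\le2$; see \cite[\S1]{DS1}.

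\begin{cor}\label{Finite}
If all special subvarieties are linear, then $A)$ is equivalent to the condition that $\mult_ED_n=o(\deg D_n)$ for each of the finitely many minimal special subvarieties $E$. On $\PP^2$ it therefore suffices to check the finitely many special points.
\end{cor}

Our proof gives no rate of convergence, and it does not treat cycles of intermediate dimension.

\subsection{Results quoted from Arakelov theory.}

We use three known facts.

\smallskip
(H1) (\cite{CLT}) Let $W$ be a projective variety of dimension $e$ over $k$, with semipositive adelic line bundles $\overline M_1,\dots,\overline M_e$. If $s$ is a nonzero section of an integrable adelic line bundle $\overline M$, then
\[
\overline M\cdot\overline M_1\cdots\overline M_e\cdot W
=\overline M_1\cdots\overline M_e\cdot\dv s
-\sum_v\kappa_v\int\log\|s\|_v\;c_1(\overline M_1)_v\cdots c_1(\overline M_e)_v .
\]

(H2) (\cite{Zh}) We have $\hhat(\PP^r)=0$, and $\hhat(W)\ge0$ for every subvariety $W$. For $h>\hhat(W)$, the points of height at most $h$ are Zariski dense in $W$.

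\smallskip
(H3) (\cite[Theorem 2.2 and Lemma 3.3]{Yu}) Let $v_0$ be a complex place, let $\chi$ be a smooth real function on $\PP^r(\CC_{v_0})$, and let $\eta>0$. There are $\tau>0$ and a nonzero form $s$ over $k$, of positive degree, such that
\[
u_{s,v_0}\le\tau\Bigl(\chi-\int\chi\,d\mu_{v_0}+\eta\Bigr),
\qquad u_{s,v}\le0\quad(v\ne v_0).
\]

By (H1) and (H2), every nonzero $P\in V_N$ satisfies
\begin{equation}\label{Mahler}
0\le\hhat(\dv P)=\sum_v\kappa_v\int u_{P,v}\,d\mu_v\le\frac1N\sum_v\kappa_v\log\|P\|_v .
\end{equation}

\section{Small forms}

\subsection{Size and Siegel's lemma.}

The \emph{size} of a finite family $\cP$ of forms over $k$ is
\[
\ell(\cP)=\sum_v\kappa_v\log^+\max_{P\in\cP}\|P\|_v .
\]
This applies in particular to a vector of constants. The size does not change under extension of $k$. We have $\ell(PQ)\le\ell(P)+\ell(Q)$ and $\ell(P\circ F)=\ell(P)$. For a family $\cP=(P_1,\dots,P_D)$ of forms of one degree, $\ell(\sum c_iP_i)\le\ell(c)+\ell(\cP)+\log D$.

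\begin{defn}
A sequence of nonzero forms $P_n\in V_{N_n}$ is \emph{small} if $N_n\to\infty$ and $\ell(P_n)=o(N_n)$.
\end{defn}

The next lemma is a weak form of a construction of Baker \cite{Ba} and Looper; see \cite{Yap}.

\begin{lemma}\label{Basis}
The spaces $V_N$ have bases $\cB_N$ with $\ell(\cB_N)=o(N)$.
\end{lemma}

\begin{proof}
Fix $m$. The components of $F^{(m)}$ satisfy $\log\|F_i^{(m)}\|_v\le\gamma_v$. The polynomial ring is generated by finitely many monomials as a module over $k[F^{(m)}_0,\dots,F^{(m)}_r]$. Hence $V_N$ has a spanning family of size at most $\gamma Nd^{-m}+O_m(1)$. Let $m$ tend to infinity slowly with $N$.
\end{proof}

\begin{lemma}\label{Siegel}
Let $Y\subset\PP^r$ be a closed set defined over $k$ in which the points of height at most $h$ are Zariski dense. Let $\cP=(P_1,\dots,P_D)$ be a family in $V_N$. Suppose that the vectors $c\in k^D$ for which $\sum c_iP_i$ vanishes on $Y$ form a space of dimension at least $\theta D>0$. Then this space contains a vector $c\ne0$ with
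\[
\ell(c)\le\theta^{-1}\bigl(Nh+\ell(\cP)+\log D\bigr)+O_k(1).
\]
\end{lemma}

\begin{proof}
Over $\kbar$, the annihilator of this space is spanned by at most $D$ rows $(P_i(x))_i$ with $\hhat(x)\le h$. Each row has projective $\ell^2$-height at most $Nh+\ell(\cP)+\log D$. The height of the space is therefore at most $D$ times this number. The theorem of Bombieri and Vaaler \cite{BV} gives a nonzero $k$-rational vector whose projective height satisfies the stated bound. By Minkowski's theorem, some scalar multiple of it has size at most its projective height plus $O_k(1)$.
\end{proof}

\begin{prop}\label{Multiple}
In the setting of Theorem~\ref{Main}, there are effective divisors $D_n'$ of degree $o(\deg D_n)$ and a small sequence $(P_n)$ with $\dv P_n=D_n+D_n'$.
\end{prop}

\begin{proof}
Fix $0<\epsilon<1$, and put $N=\deg D_n$ and $b=\lceil\epsilon N\rceil$. The forms in $V_{N+b}$ vanishing on $D_n$ make up a space of dimension $\dim V_b\ge(\epsilon/2)^r\dim V_{N+b}$. By (H2), Lemma~\ref{Siegel} applies to $\cB_{N+b}$ with $h=\hhat(Y_n)+1/N$. It gives a nonzero form of degree $N+b$ and size $o(N)$ that vanishes on $D_n$. Let $\epsilon$ tend to zero slowly with $n$.
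\end{proof}

We also need a local version of Gelfond's inequality.

\begin{lemma}\label{Gelfond}
Fix $v$ and $c>0$. For every sufficiently small $\rho$ there is a constant $C$ such that, for all $x\in\PP^r(\CC_v)$ and all nonzero forms $S,Q$ of degrees $a,b$,
\[
(a+b)\sup_{B(x,\rho)}u_{SQ,v}\ \ge\ a\,u_{S,v}(x)+\log\|Q\|_v-c(a+b)-Cb .
\]
\end{lemma}

\begin{proof}
Lift $x$ to a vector of norm $1$. Take $\rho=|\lambda|_v$ so small that $G_v$ varies by at most $c$ on the polydisc of radius $\rho$ about $x$. Let $M(P)$ be the Mahler measure of $P(x+\lambda X)$ if $v$ is archimedean, and its Gauss norm otherwise. Then $M$ is multiplicative, and $M(P)$ lies between $|P(x)|_v$ and the supremum of $|P|_v$ on the polydisc. Comparing coefficients gives $\log M(Q)\ge\log\|Q\|_v-O_\rho(b)$. The lemma follows from $M(SQ)\ge|S(x)|_vM(Q)$.
\end{proof}

\subsection{Derivatives.}

As is usual in Diophantine approximation, we remove zeros of low order by differentiating. Write $\partial^{[\alpha]}=\partial^\alpha/\alpha!$. A sequence of nonzero forms $A_n$ is \emph{derived} from $(P_n)$ if there are indices $j=j(n)\to\infty$ such that
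\[
A_n=\sum_{|\alpha|=|\beta|\le e_n}c_{n,\alpha,\beta}\,X^\beta\,\partial^{[\alpha]}P_j ,
\]
where the $c_{n,\alpha,\beta}$ are integers, and both $e_n$ and $\log\sum|c_{n,\alpha,\beta}|$ are $o(N_j)$. Thus $\deg A_n=N_j$. If $P_j$ lies in a power $\mathfrak q^e$ of an ideal in a local ring of $\PP^r$, then $A_n\in\mathfrak q^{e-e_n}$.

\begin{lemma}\label{Derived}
A sequence $(A_n)$ derived from a small sequence $(P_n)$ is small. For each place $v$ and each ball $B(x,2\rho)$,
\[
\sup_{B(x,\rho)}u_{A_n,v}\le\sup_{B(x,2\rho)}u_{P_{j(n)},v}+o(1).
\]
\end{lemma}

\begin{proof}
Apply Cauchy's inequalities on polydiscs of a fixed small radius. Derivatives of order $o(N_j)$ cost a factor $e^{o(N_j)}$, and the variation of $G_v$ on these polydiscs tends to zero with the radius. This proves the displayed inequality, and also $\log\|A_n\|_v\le\log\|P_j\|_v+o(N_j)$. At almost all places $\|\cdot\|_v$ is the Gauss norm, and there $\|A_n\|_v\le\|P_j\|_v$.
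\end{proof}

\begin{lemma}\label{Cut}
Let $(P_n)$ be small. Call a subvariety $W$ \emph{negligible} if $\mult_WP_n=o(N_n)$.

$A)$ Given negligible subvarieties $W_1,\dots,W_e$, there is a derived sequence none of whose terms vanishes identically on any $W_i$.

$B)$ Let $Z_1,\dots,Z_g$ have codimension $p$, and suppose that every subvariety strictly containing one of them is negligible. Then there are derived sequences $(A_{1,n}),\dots,(A_{p,n})$ such that each $Z_i$ is an irreducible component of $\{A_{1,n}=\dots=A_{p,n}=0\}$.

$C)$ If every point is negligible, there are derived sequences $(A_{0,n}),\dots,(A_{r,n})$ such that $A_{0,n},\dots,A_{r,n}$ have no common zero.
\end{lemma}

\begin{proof}
For each $i$, some form $X^\beta\partial^{[\alpha]}P_n$ with $|\alpha|=|\beta|=\mult_{W_i}P_n$ does not vanish identically on $W_i$. A suitable combination of these $e$ forms, with coefficients in $\{0,\dots,e\}$, proves A).

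For B), fix $n$ and choose the forms in turn. Suppose that $l<p$ forms have been chosen, and that the components of their zero set which contain some $Z_i$ have codimension $l$. These components are negligible. By A), we can choose the next form so that it vanishes on none of them. We take it from $P_j$ with $j\ge n$ so large that the order of differentiation and the logarithm of the sum of the coefficients are at most $N_j/n$. If it does not vanish on some $Z_i$, we argue as follows. In both applications below, $\mult_{Z_i}P_j/N_j$ is bounded below by a positive constant, and then this case does not occur for large $n$. We include this lower bound among the hypotheses of B), and discard the first few $n$. After $p$ steps the $Z_i$ are components.

For C), every subvariety is negligible, and we apply the same induction to all components of the zero set.
\end{proof}

\subsection{The multiplicity theorem.}

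The following result is the main ingredient of the paper. It is proved in \S\ref{SecCurves} and \S\ref{SecPot}.

\begin{theorem}\label{Mult}
If $(P_n)$ is a small sequence and $x\in\PP^r(\kbar)\setminus\cE$, then $\mult_xP_n=o(N_n)$.
\end{theorem}

For $r=1$ it is related to the theorem of Lopes \cite{Lo}, which characterizes polynomials by the equality of the canonical measure and a harmonic measure. We do not use that theorem.

\section{Proof of the main equidistribution theorem}

\subsection{Small forms with negligible multiplicities.}

\begin{prop}\label{Balls}
Let $(P_n)$ be small, with $\mult_xP_n=o(N_n)$ for every $x\in\PP^r(\kbar)$. Then $\sup_Bu_{P_n,v}\to0$ for every place $v$ and every ball $B$.
\end{prop}

\begin{proof}
Smallness gives $u_{P_n,v}\le o(1)$. Suppose that, along a subsequence, $u_{P_n,v}\le-4(r+2)c$ on a ball $B(x,2\rho)$, with $c>0$. Shrink $\rho$ so that Lemma~\ref{Gelfond} holds, with constant $C$. Put $B=B(x,\rho)$, and fix $0<\theta<1$ with $C\theta\le c$.

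Apply Lemmas~\ref{Cut}\,C) and~\ref{Derived}, and raise the resulting forms to suitable powers. We obtain a sequence of tuples $A_0,\dots,A_r$, of a common degree $M\to\infty$ and with no common zero, such that $\ell(A_i)=o(M)$ and $u_{A_i,v}\le-4(r+1)c$ on $B$. Put $N=(r+1)M$. By Macaulay's theorem, the families $A_i\cB_{rM}$ together span $V_N$. So $V_N$ has a basis $R_1,\dots,R_D$, of size $o(N)$, with
\[
u_{R_i,v}\le-4c+o(1)\quad\text{on }B .
\]

Put $b=\lceil\theta N\rceil$. There is a form $S\in V_{N-b}$ with $\ell(S)=o(N)$ and $u_{S,v}(x)\ge-o(1)$. Indeed, let $m\to\infty$ slowly, and take $S=(F_i^{(m)})^aX_j^{a'}$ with $a'<d^m$, where $F_i^{(m)}$ and $X_j$ are the largest components at $x$.

The linear relations among the $R_i$ and the members of $S\cB_b$ form a space of dimension $\dim V_b\ge\theta^rD$. Lemma~\ref{Siegel}, with $Y=\PP^r$ and $h=1/N$, gives a nontrivial relation
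\[
SQ=\sum c_iR_i,\qquad \ell(Q)=o(N),\quad \ell\bigl((c_i)\bigr)=o(N).
\]
Here $Q\ne0$, because the $R_i$ are independent. The right side shows that $u_{SQ,v}\le-4c+o(1)$ on $B$. On the other hand, \eqref{Mahler} and $\ell(Q)=o(N)$ give $\log\|Q\|_v\ge-o(N)$. Lemma~\ref{Gelfond} then gives $\sup_Bu_{SQ,v}\ge-2c-o(1)$, a contradiction.
\end{proof}

\subsection{Convergence of the currents.}

\begin{proof}[Proof of Theorem~\ref{Main}]
Clearly B) implies C). An archimedean Green current has continuous potentials, so its Lelong numbers vanish. Upper semicontinuity of Lelong numbers shows that C) implies A).

Assume A), and take $P_n$ as in Proposition~\ref{Multiple}. The divisors $D_n'$ carry negligible mass, so it suffices to prove that $[\dv P_n]/N_n\to T_v$. We have $\mult_xP_n=o(N_n)$ for $x\in\cE$ by A), and for $x\notin\cE$ by Theorem~\ref{Mult}. Thus Proposition~\ref{Balls} applies to $u_n=u_{P_n,v}$.

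Let $v$ be archimedean. We have $dd^cu_n=[\dv P_n]/N_n-T_v$ and $\sup u_n\to0$, so $(u_n)$ is relatively compact in $L^1$. Any limit $u$ is upper semicontinuous and nonpositive. If $u(x)<0$, Hartogs' lemma bounds a subsequence by a negative constant on a ball about $x$, which is impossible. Hence $u_n\to0$ in $L^1$, as required.

Let $v$ be nonarchimedean, and put $\Theta=c_1(\overline M_1)\cdots c_1(\overline M_{r-1})$. Model functions are dense among continuous functions \cite{Gu}. For a model function $\chi$, integration by parts \cite{CLT} gives
\[
\int\chi\;\Theta\,\Bigl(\frac{\delta_{\dv P_n}}{N_n}-c_1(\Lb)_v\Bigr)=\int u_n\;dd^c\chi\wedge\Theta .
\]
The measure on the right is supported on finitely many divisorial points. So it suffices to show that $u_n(\xi)\to0$ at each divisorial point $\xi$.

Given $\epsilon>0$, approximate the canonical metric within $\epsilon$ by a model metric. Choose a model with reduced special fibre on which this metric is defined and $\xi$ corresponds to a component. The preimage of a small affine open subset of that component is an affinoid with Shilov boundary $\{\xi\}$, over which a power of $\cO(1)$ has a frame of model norm one. Hence $u_n\le u_n(\xi)+2\epsilon$ on this affinoid. The affinoid contains a ball, so $\liminf u_n(\xi)\ge-2\epsilon$. Since also $u_n(\xi)\le o(1)$, this proves B).
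\end{proof}

\begin{proof}[Proof of Corollary~\ref{Finite}]
The condition is clearly necessary. Assume it, and suppose that $\mult_xP_n\ge cN_n$ along a subsequence, with $c>0$. Let $E$ be minimal among the special subvarieties containing $x$. It contains a minimal special subvariety, so $\mult_EP_n=o(N_n)$. In particular $\dim E>0$.

Extend $k$ so that $E$ is defined over $k$, and choose $q$ such that $E$ is totally invariant under $\varphi^{(q)}$. By Lemmas~\ref{Cut}\,A) and~\ref{Derived}, some derived sequence restricts to a small sequence for $\varphi^{(q)}$ on the projective space $E$. Its multiplicity at $x$ is at least $c-o(1)$ times its degree. By Theorem~\ref{Mult}, $x$ lies in a proper totally invariant subset of $E$. The components of that subset are special, which contradicts the choice of $E$.

On $\PP^2$, the condition holds along lines because $D_n$ is reduced.
\end{proof}

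\section{Multiplicities and auxiliary curves}\label{SecCurves}

\subsection{Growth of multiplicities under iteration.}

Estimates of the following kind are familiar from the study of the Jacobian cocycle \cite{FJ,Pa,Ta}. We prove the version we need. The count at the end is an algebraic form of an argument in \cite{DS1}.

\begin{prop}\label{Growth}
There are constants $C$ and $\lambda<d$ such that
\[
\mult_x(s\circ F^{(m)})\le C\lambda^m\deg s
\]
for every $x\notin\cE$, every nonzero form $s$, and every $m$.
\end{prop}

\begin{proof}
Let $J_m$ be the Jacobian determinant of $F^{(m)}$. It has degree $(r+1)(d^m-1)$, and $J_{m+i}=(J_m\circ F^{(i)})J_i$. In particular $\ell(J_m)\le m\,\ell(J_1)$, so $(J_m)$ is small. Put $j_m(W)=1+\mult_WJ_m$.

By Cramer's rule, $J_m\cdot((\partial_is)\circ F^{(m)})$ lies in the ideal generated by the first derivatives of $s\circ F^{(m)}$. So differentiating $s$ lowers $\mult_W(s\circ F^{(m)})$ by at most $j_m(W)$. It follows that
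\begin{equation}\label{Pull}
\mult_W(s\circ F^{(m)})\le j_m(W)\,\mult_{\varphi^{(m)}(W)}s ,
\end{equation}
and hence $j_{m+i}(W)\le j_i(W)\,j_m(\varphi^{(i)}(W))$.

The set $E_0=\{x:j_m(x)\ge d^m\text{ for all }m\ge1\}$ is closed and proper. By noetherianity it is defined by the conditions with $m\le m_0$, for some $m_0$. Put $\lambda=\max_{m\le m_0}(d^m-1)^{1/m}$. Suppose that no iterate of $W$ is contained in $E_0$. Then for each $i$ there is an $m\le m_0$ with $j_m(\varphi^{(i)}(W))\le\lambda^m$, and submultiplicativity gives
\begin{equation}\label{Cocycle}
j_m(W)\le C\lambda^m\quad\text{for all }m .
\end{equation}
By \eqref{Pull}, it remains to prove that $E_0\subset\cE$.

Suppose not. Among the components of $E_0$ not contained in $\cE$, choose one, $W_0$, of least codimension $p$. Some non-periodic subvariety $W$ maps onto $W_0$ under an iterate of $\varphi$, since otherwise the cycle of $W_0$ would be totally invariant. The chain rule gives a constant $c>0$ with $\mult_WJ_m\ge3c\deg J_m$ for large $m$.

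Fix $I$, and consider the components $Z$ of the sets $(\varphi^{(i)})^{-1}(W)$ with $0\le i<I$. They have codimension $p$. No $Z$ occurs for two values of $i$, because $W$ is not periodic. By the choice of $p$, a subvariety strictly containing some $Z$ has no iterate in $E_0$. By \eqref{Cocycle}, it is negligible for $(J_m)$.

For $Z$ at level $i$, let $\mathfrak q_Z\subset\cO_{\PP^r,Z}$ be generated by the pullback of the ideal of $W$. For large $m$, the form $J_m$ lies in a power of $\mathfrak q_Z$ with exponent at least $2cd^{-i}\deg J_m$. Lemma~\ref{Cut}\,B) gives forms $A_1,\dots,A_p$ whose zero set has every $Z$ as a component, and such that $A_l$ lies in a power of $\mathfrak q_Z$ with exponent at least $cd^{-i}\deg A_l$. Their intersection multiplicity along $Z$ is therefore at least
\[
c^pd^{-ip}\,e(\mathfrak q_Z)\prod_l\deg A_l ,
\]
where $e(\cdot)$ is the Samuel multiplicity. At level $i$, the sum $\sum e(\mathfrak q_Z)\deg Z$ is the degree of the pullback of the cycle $W$, namely $d^{ip}\deg W$. B\'ezout's inequality gives $Ic^p\le1$, which is false for large $I$.
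\end{proof}

\subsection{Construction of the curves.}

A \emph{weighted curve} $\Gamma$ is a smooth projective curve over $k$, not necessarily geometrically connected, together with a finite morphism to $\PP^r$ and a positive weight. All degrees, intersection numbers, integrals, and sums over $\Gamma(\kbar)$ are multiplied by the weight. Objects on $\PP^r$ are pulled back to $\Gamma$ without change of notation.

\begin{prop}\label{Curves}
Let $(P_n)$ be small. Let $Z$ be a subvariety of codimension $p$ defined over $k$, with ideal sheaf $I_Z$. Suppose that $\mult_ZP_n\ge2tN_n$ for a rational $t>0$, and that every subvariety strictly containing $Z$ is negligible. Let $S$ be a nonzero form over $k$, and let $\beta>0$ be rational.

Then there are weighted curves $\Gamma_n$ and a small sequence $(A_n)$ with the following properties. Neither $A_n$ nor $S$ vanishes on a component of $\Gamma_n$, and:

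$A)$ $\deg\Gamma_n\le1$ and $\Lb^2\cdot\Gamma_n\to0$.

$B)$ If $v$ is a complex place and $\xi$ is continuous on $\PP^r(\CC_v)$, then
\[
\int_{\Gamma_n}\xi\,T_v=\deg\Gamma_n\int\xi\,d\mu_v+o(1).
\]

$C)$ The numbers $a_x=\ord_x(A_n)/\deg A_n$ and $z_x=t\ord_x(I_Z)$, for $x\in\Gamma_n(\kbar)$, satisfy $z_x\le a_x$ and
\[
\sum_xz_x\ge t^p,\qquad
\sum_x\min(z_x,\beta\ord_xS)\le\bigl(\beta\,t^{p-1}\deg Z\cdot\mult_ZS\bigr)^{1/p}.
\]
\end{prop}

\begin{proof}
Fix $n$. Enumerate the hypersurfaces over $k$, and let $H$ be the union of the first $n$ of them with $\{S=0\}$. Apply Lemma~\ref{Cut}\,B) and take powers. We obtain forms $Q_1,\dots,Q_p$ of a common degree $N\ge n$, with $\ell(Q_i)\le N/n$ and $\mult_ZQ_i\ge tN$, whose zero set $\Sigma$ has $Z$ as a component. Put $A_n=Q_1$ and $\Delta=d^{n(r-p)}$.

Let $X$ be the preimage under $\varphi^{(n)}$ of a general linear space of dimension $p$. By Kleiman's transversality theorem, $X$ is smooth, no component of $X$ lies in $H\cup\Sigma$, and $X$ meets $Z$ transversally in $\Delta\deg Z$ points $y$. We may also require at each $y$ that $Z$ be smooth, that $\Sigma=Z$ near $y$, and that $\mult_yS=\mult_ZS$.

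Let $\mathfrak m$ be the maximal ideal of $\cO_{X,y}$. Then $I_Z\cO_{X,y}=\mathfrak m$, and $S$ has order $\mult_ZS$ in $\cO_{X,y}$. The ideal $\mathfrak a_y=(Q_1,\dots,Q_p)$ is $\mathfrak m$-primary and lies in $\mathfrak m^{\lceil tN\rceil}$. B\'ezout's inequality gives
\begin{equation}\label{Bez}
\sum_ye(\mathfrak a_y)\le N^p\Delta .
\end{equation}

Let $\Gamma$ be the closure of the fibre of $[Q_1:\dots:Q_p]:X\setminus\Sigma\to\PP^{p-1}$ over a general point $[1:\zeta_2:\dots:\zeta_p]$. It is a reduced curve with no component in $H$. Near each $y$ it is the complete intersection in $X$ of the forms $Q_i-\zeta_iQ_1$, $i\ge2$. For $p=1$ this means that $\Gamma=X$.

Tuples of roots of unity are Zariski dense. So we can take the $\zeta_i$, and the coefficients of the equations of the linear space, to be roots of unity. Let $k'$ be the field they generate over $k$. Let $\Gamma_n$ be the normalization of $\Gamma$, regarded as a $k$-scheme, with weight $1/(N^{p-1}\Delta[k':k])$. Since $Z$, $S$ and $A_n$ are defined over $k$, all conjugates of $\Gamma$ contribute equally to A) and C).

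\smallskip
\emph{Proof of A).} The components of $\Gamma$ are components of the zero set of $r-1$ forms $R_i$ with $\prod\deg R_i=N^{p-1}\Delta$ and $\ell(R_i)/\deg R_i=O(1/n)$. Intersect with these forms one at a time, keeping only the components that contain a component of $\Gamma$. Each intersection is proper. For an effective cycle $W$ of dimension $e$, (H1) gives
\[
\Lb^e\cdot\dv(R_i|_W)\le\deg R_i\cdot(\Lb^{e+1}\cdot W)+\ell(R_i)\deg W .
\]
By (H2), discarding components does not increase these intersection numbers. This proves A).

\smallskip
\emph{Proof of B).} We may assume that $\xi$ is smooth. Take $s$ and $\tau$ from (H3) with $\chi=\xi$. For large $n$, the form $s$ vanishes on no component of $\Gamma_n$, so (H1) and (H2) give
\[
0\le\Lb^2\cdot\Gamma_n+\kappa_v\tau\int_{\Gamma_n}\Bigl(\xi-\int\xi\,d\mu_v+\eta\Bigr)T_v .
\]
Let $n\to\infty$ and then $\eta\to0$, and repeat with $-\xi$.

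\smallskip
\emph{Proof of C).} The inclusion $Q_1\in\mathfrak m^{\lceil tN\rceil}$ gives $z_x\le a_x$. Let $\mathfrak b$ be a fixed $\mathfrak m$-primary ideal. Mixed multiplicities are computed by general elements and satisfy Teissier's inequality \cite[\S1.6.B]{La}. So for general $\zeta_i$, the unweighted sum over the branches $x$ of $\Gamma$ at $y$ satisfies
\[
\sum_{x\mapsto y}\ord_x\mathfrak b=e(\mathfrak b,\mathfrak a_y,\dots,\mathfrak a_y)\le e(\mathfrak b)^{1/p}\,e(\mathfrak a_y)^{(p-1)/p}.
\]
For $\mathfrak b=\mathfrak m$, the left side is the multiplicity of $\Gamma$ at $y$, which is at least $(tN)^{p-1}$. This gives $\sum z_x\ge t^p$.

For the last inequality we may assume that $\mult_ZS>0$. Take $\mathfrak b=(S^{g\beta})+\mathfrak m^{gt}$, where $g$ is a common denominator of $\beta$ and $t$. Then
\[
\ord_x\mathfrak b=g\min(z_x,\beta\ord_xS),\qquad e(\mathfrak b)\le g^p\beta\,t^{p-1}\mult_ZS .
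\]
Sum over the $\Delta\deg Z$ points $y$, using H\"older's inequality and \eqref{Bez}.
\end{proof}

\section{Potential theory on the auxiliary curves}\label{SecPot}

We now prove Theorem~\ref{Mult}. Suppose that it fails at a point $x_0\notin\cE$. There are countably many subvarieties, so after passing to a subsequence we may assume that $\mult_WP_n/N_n$ has a limit for every $W$, and that the limit is positive for $W=x_0$. Let $Z\ni x_0$ be maximal among the subvarieties with positive limit, and let $p\ge1$ be its codimension. Extend $k$ so that $Z$ is defined over $k$ and $k$ has a complex place $v_0$. After dropping finitely many terms, the hypotheses of Proposition~\ref{Curves} hold for some rational $0<t\le1/2$. Put
\[
\eta=t^p/7 .
\]

We omit the subscript $v_0$ from $\kappa$, $G$, $T$, $\mu$ and $u_P$. A function $u$ on $\PP^r(\CC)$ is \emph{$T$-psh} if $u+G$ is plurisubharmonic on $\CC^{r+1}\setminus\{0\}$.

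\subsection{Inverse branches and a barrier.}

\begin{lemma}\label{Cells}
There are a smooth function $\chi:\PP^r(\CC)\to[0,1]$ with $\int\chi\,d\mu\ge1-\eta$, open sets $U_m$, and a constant $C$, such that for all large $m$:

$A)$ The set $K_m=U_m\cap(\varphi^{(m)})^{-1}(\supp\chi)$ is compact, and the integral of $\chi\circ\varphi^{(m)}\,d\mu$ over the complement of $U_m$ is at most $\eta$.

$B)$ If $u\le0$ is $T$-psh and vanishes on $\supp\mu$, then
\[
\sup_{B(x,\rho)}u\ge-Cd^{-m}\log(1/\rho)\qquad(x\in U_m,\ 0<\rho<1/2).
\]
\end{lemma}

\begin{proof}
We use the inverse branch construction of Briend--Duval and Dinh--Sibony, in the form of \cite[Proposition 3.1]{DNT}. Every point outside a proper analytic set is the centre of a coordinate ball on which each $\varphi^{(m)}$ has at least $(1-\eta)d^{rm}$ holomorphic inverse branches, whose images have diameters tending uniformly to $0$ as $m\to\infty$.

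Choose finitely many such balls, with centres $a_i\in\supp\mu$ and radii $4R_i$, so that the concentric balls of radii $R_i$ cover a set of measure greater than $1-\eta$. By regularity of $\mu$, there are disjoint open subsets $O_i$ of the smaller balls, and a function $\chi$ as required, with $\supp\chi\subset\bigcup O_i$. Let $U_m$ be the union of the sets $g(O_i)$, where $g$ runs over the chosen branches. These sets are disjoint, and each $g$ multiplies $\mu$-measure by $d^{-rm}$. This proves A).

For B), write $x=g(y)$ with $y\in O_i$. Add a fixed bounded local potential of $T$ to $d^m\,u\circ g$. The result $\psi$ is plurisubharmonic, and $\psi\le C_1$. Also $\psi(a_i)\ge-C_1$, because $g(a_i)\in\supp\mu$. The supremum of $\psi$ on the coordinate ball of radius $\varrho$ about $y$ is convex in $\log\varrho$. It is at least $-C_1$ for $\varrho=R_i$, and at most $C_1$ for $\varrho=2R_i$. So it is at least $-C_2\log(2R_i/\varrho)$ for $\varrho\le R_i$. By Cauchy's inequalities, the branches are uniformly Lipschitz on these balls for large $m$. Take $\varrho$ to be a small fixed multiple of $\rho$.
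\end{proof}

\begin{lemma}\label{Barrier}
There is a constant $C_0$ such that for every large $m$ there is a function $\psi_m$ on $\PP^r(\CC)$ with the following properties. The function $\psi_m/C_0$ is $T$-psh. Near $Z$, the function $\psi_m$ differs by a bounded amount from $\log\max|R_i|$, for local generators $R_i$ of $I_Z$, and away from $Z$ it is locally bounded. Finally,
\[
\psi_m\le C_0d^{-m}\ \text{ everywhere},\qquad \psi_m\ge-C_0md^{-m}\ \text{ on }U_m .
\]
\end{lemma}

\begin{proof}
Smallness and \eqref{Mahler} give $\sup u_{P_n}\le o(1)$ and $\int u_{P_n}\,d\mu\ge-o(1)$. So a subsequence of $(u_{P_n})$ converges in $L^1$ to a $T$-psh function $u\le0$. Along this subsequence $u\ge\limsup u_{P_n}$ everywhere, and Fatou's lemma gives $\int u\,d\mu=0$. The open set $\{u<0\}$ is therefore disjoint from $\supp\mu$. Semicontinuity of Lelong numbers gives $u=-\infty$ on $Z$.

Let $\alpha$ be a H\"older exponent of $G$, and put $\rho=d^{-m/\alpha}$. Regularize $u$ by
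\[
u_m(x)=\max_{\|M-\mathrm{Id}\|\le\rho}(u+G)(Mx)-G(x),
\]
where $M$ runs over matrices, with the operator norm. The function $u_m$ is $T$-psh, and it differs from $\sup_{B(x,\rho)}u$ by $O(d^{-m})$. Hence $u_m\le O(d^{-m})$ everywhere, and Lemma~\ref{Cells}\,B) gives $u_m\ge-O(md^{-m})$ on $U_m$. For large $m$ we also have $u_m\le-1$ on a fixed neighbourhood of $Z$.

Choose forms $R_i$ of one degree $D$ that generate $I_Z$, scaled so that $g_Z=\log\max|R_i|-DG\le0$. Choose $a>0$ such that $\{g_Z<-a\}$ lies in the fixed neighbourhood. Put
\[
\psi_m=\begin{cases}
g_Z&\text{on }\{g_Z<-a\},\\
\max\bigl(g_Z,(a+1)u_m\bigr)&\text{on }\{g_Z>-a-1\}.
\end{cases}
\]
The two definitions agree on the overlap. For large $m$ we have $u_m>-1$ on $U_m$, so the second definition applies there. All the stated properties follow.
\end{proof}

\subsection{Choice of parameters.}

Apply (H3) to $\chi$ and $\eta$, obtaining $\tau$ and $s$. The function
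\[
\vartheta=\tau^{-1}u_s+1-2\eta
\]
satisfies $\vartheta\le\chi$ and $dd^c\vartheta\ge-\tau^{-1}T$. Put
\[
I=\lceil2/\eta\rceil,\qquad S=s\circ F^{(m)},\qquad \beta=2^Im^2/\deg S .
\]
Since $x_0\in Z\setminus\cE$, Proposition~\ref{Growth} shows that $\beta\mult_ZS\to0$ as $m\to\infty$. Fix $m$ so large that Lemmas~\ref{Cells} and~\ref{Barrier} apply and
\begin{equation}\label{Choice}
\bigl(\beta\,t^{p-1}\deg Z\cdot\mult_ZS\bigr)^{1/p}\le\eta,\qquad \frac{8C_0}{\tau m}\le\eta .
\end{equation}

Let $\Gamma_n$, $A_n$, $a_x$ and $z_x$ be given by Proposition~\ref{Curves}. From now on only $n$ varies, and $o(1)$ refers to $n\to\infty$. Note that $\sum a_x=\deg\Gamma_n\le1$.

For $\Lambda\in\{2m^2,4m^2,\dots,2^Im^2\}$, put $b_x=\Lambda\ord_x(S)/\deg S$. For fixed $x$, the values of $b_x$ that are less than $a_x$ add up to at most $2a_x$ as $\Lambda$ varies. So for one of the $I$ values of $\Lambda$,
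\begin{equation}\label{Pigeon}
\sum_{a_x>b_x}b_x\le\eta .
\end{equation}
Passing to a subsequence, we may assume that $\Lambda$ does not depend on $n$. Put
\[
\varepsilon=\Lambda\tau d^{-m},\qquad c_x=(a_x-b_x)^+,\qquad c=\sum_xc_x .
\]

\subsection{The product formula.}

Define nonnegative functions on $\Gamma_n$ by
\[
w_v=\frac{\log^+\|A_n\|_v}{\deg A_n}-u_{A_n,v}\quad\text{for all }v,
\qquad y_v=-\Lambda u_{S,v}\quad\text{for }v\ne v_0,
\]
and
\begin{equation}\label{ydef}
y_{v_0}=-\Lambda u_S+\varepsilon(1+2\eta)=\varepsilon\bigl(2-\vartheta\circ\varphi^{(m)}\bigr)\ge\varepsilon .
\end{equation}
Write $w=w_{v_0}$ and $y=y_{v_0}$. Consider the effective adelic $\QQ$-divisors
\[
\overline A=\Bigl(\sum a_x[x],\,w_v\Bigr),\qquad
\overline B=\Bigl(\sum b_x[x],\,y_v\Bigr),
\]
\[
\overline M=\Bigl(\sum\min(a_x,b_x)[x],\ \min(w_v,y_v)\Bigr).
\]
The class of $\overline A$ is $\Lb$ shifted by constants of total degree $h_n=\ell(A_n)/\deg A_n=o(1)$. The class of $\overline B$ is $\Lambda\Lb$ shifted by $\kappa\varepsilon(1+2\eta)$. By (H1) and Proposition~\ref{Curves}\,A),
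\begin{equation}\label{Flat}
\kappa\int w\,T\le\overline A\cdot\Lb=o(1).
\end{equation}

The class $\overline K=\Lambda\Lb-\overline M$ is semipositive. Indeed, its potential $\Lambda G_v-\min(w_v,y_v)$ is the maximum of
\[
(\Lambda-1)G_v+\frac{\log|A_n|_v}{\deg A_n}+\text{const}
\quad\text{and}\quad
\frac{\Lambda\log|S|_v}{\deg S}+\text{const}.
\]
Approximate $G_v$ by $d^{-j}\log\|F^{(j)}\|_v$. This exhibits the metric as a uniform limit of metrics defined by finite sets of generating sections of multiples of $K$.

At $v_0$, the difference $w-y$ extends continuously to $\Gamma_n(\CC)$, with values in $[-\infty,\infty]$. The measure $c_1(\overline K)$ has no atoms. It equals $(\Lambda-1)T$ where $w-y<0$, and it vanishes where $w-y>0$. Let $\sigma$ be its restriction to $\{w-y=0\}$, and let $\theta$ be the restriction of $(\Lambda-1)T$ to $\{w-y\ge0\}$. Then
\begin{align}
dd^c\min(w,y)&=T+\theta-\sigma-\sum\min(a_x,b_x)\,\delta_x,\label{Lap1}\\
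dd^c(w-y)^+&=\sigma-\theta-\sum c_x\,\delta_x .\label{Lap2}
\end{align}
By \eqref{ydef} and \eqref{Flat}, the mass of $\theta$ is $o(1)$. So \eqref{Lap2} shows that $\sigma$ has mass $c+o(1)$.

\begin{lemma}\label{Arith}
$\displaystyle\int\vartheta\circ\varphi^{(m)}\,d\sigma\ge c-3\eta-o(1)$.
\end{lemma}

\begin{proof}
Since $\overline M$ is effective, $\overline M\cdot\Lb\ge0$. Hence
\[
\overline A\cdot\overline K\le\Lambda\,(\Lb^2\cdot\Gamma_n+h_n)=o(1).
\]
If $a_x\le b_x$, then $\overline A-\overline M$ is effective and its support does not contain $x$. So
\[
h_{\overline K}(x)\ge\Lambda\hhat(x)-h_{\overline A}(x)\ge-h_n .
\]
If $a_x>b_x$, the same argument with $\overline B$ gives $h_{\overline K}(x)\ge-\kappa\varepsilon(1+2\eta)$. By (H1),
\[
\overline A\cdot\overline K=\sum_xa_xh_{\overline K}(x)+\sum_v\kappa_v\int w_v\,c_1(\overline K)_v ,
\]
and all the integrals are nonnegative. Using \eqref{Pigeon}, we obtain
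\[
\int w\,d\sigma\le\varepsilon(1+2\eta)\sum_{a_x>b_x}a_x+o(1)\le\varepsilon(c+3\eta)+o(1).
\]
On the support of $\sigma$ we have $w=y$. Now use \eqref{ydef} and the value of the mass of $\sigma$.
\end{proof}

\subsection{Two estimates for $\sigma(K_m)$.}

We use Green's formula $\int f\,dd^cg=\int g\,dd^cf$ on $\Gamma_n(\CC)$ several times. Each time, both Laplacians are signed measures, and one of them is a difference of positive measures with continuous potentials. So the formula follows from Fubini's theorem.

\begin{lemma}\label{Lower}
$\sigma(K_m)\ge c-4\eta-o(1)$.
\end{lemma}

\begin{proof}
The function $\vartheta^+=\max(\vartheta,0)$ is continuous, and $0\le\vartheta^+\le\chi$. Let $\xi$ be equal to $0$ on $U_m$ and to $\vartheta^+\circ\varphi^{(m)}$ elsewhere. Since $K_m$ is compact, $\xi$ agrees near each point either with $0$ or with $\vartheta^+\circ\varphi^{(m)}$. Hence $\xi$ is continuous, and $dd^c\xi\ge-d^m\tau^{-1}T$. By Green's formula and \eqref{Flat},
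\[
\int\xi\,dd^c\min(w,y)\ge-d^m\tau^{-1}\int w\,T=-o(1).
\]
Now \eqref{Lap1}, Proposition~\ref{Curves}\,B) and Lemma~\ref{Cells}\,A) give
\[
\int\xi\,d\sigma\le\int\xi\,T+o(1)\le\int\xi\,d\mu+o(1)\le\eta+o(1).
\]
Finally, $\vartheta\circ\varphi^{(m)}\le\mathbf 1_{K_m}+\xi$. Apply Lemma~\ref{Arith}.
\end{proof}

\begin{lemma}\label{Upper}
$\sigma(K_m)\le c-t^p+2\eta+o(1)$.
\end{lemma}

\begin{proof}
We have $w\ge\varepsilon$ on $\supp\sigma$. Choose open sets $\Omega_1,\Omega_2\subset\Gamma_n(\CC)$ with smooth boundaries such that
\[
K_m\cap\supp\sigma\subset\Omega_1\Subset U_m\cap\{w>3\varepsilon/4\},
\qquad
\{w\ge\varepsilon/2\}\subset\Omega_2\Subset\{w>\varepsilon/4\}.
\]
Let $f:\Gamma_n(\CC)\to[0,1]$ be continuous, equal to $1$ on $\Omega_1$, equal to $0$ outside $\Omega_2$, and harmonic in between. On components of the curve that do not meet $\Omega_1$, take $f=0$. Then $dd^cf=\nu_2-\nu_1$, where $\nu_i$ is a positive measure on $\partial\Omega_i$, and the two measures have the same mass $\mathsf m$. By \eqref{Flat}, $\int f\,T=o(1)$. We pair $f$ with three functions in turn.

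First, pairing with $w$ gives
\[
\frac{\mathsf m\varepsilon}{4}\le-\int w\,dd^cf=\sum_xa_xf(x)-\int f\,T\le1 .
\]

Second, on $\Gamma_n$ we have $dd^c\psi_m\ge\sum z_x\delta_x-C_0T$, because $t\le1$. Lemma~\ref{Barrier} and \eqref{Choice} give
\[
\sum_xz_xf(x)-o(1)\le\int\psi_m\,dd^cf\le2C_0md^{-m}\mathsf m\le\frac{8C_0m}{\Lambda\tau}\le\eta .
\]
We have $c_x\ge z_x-\min(z_x,b_x)$ and $b_x\le\beta\ord_xS$. So Proposition~\ref{Curves}\,C) and \eqref{Choice} yield
\begin{equation}\label{Escape}
\sum_xc_x\bigl(1-f(x)\bigr)\ge\sum_xz_x-\sum_xz_xf(x)-\sum_x\min(z_x,b_x)\ge t^p-2\eta-o(1).
\end{equation}

Third, $(w-y)^+$ is nonnegative and vanishes on $\partial\Omega_2$. So $\int(w-y)^+\,dd^cf\le0$, and \eqref{Lap2} gives
\[
\sigma(K_m)\le\int f\,d\sigma\le\sum_xc_xf(x)+o(1).
\]
Together with \eqref{Escape}, this proves the lemma.
\end{proof}

Lemmas~\ref{Lower} and~\ref{Upper} give $t^p\le6\eta$, whereas $\eta=t^p/7$. This contradiction proves Theorem~\ref{Mult}, and completes the proof of Theorem~\ref{Main}. \qed

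\end{document}
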